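\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\begin{document}
\newtheorem{cor}{Corollary}
\newtheorem{theorem}[cor]{Theorem}
\newtheorem{prop}[cor]{Proposition}
\newtheorem{lemma}[cor]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[cor]{Definition}

\newcommand{\cz}{{\mathbb C}}
\newcommand{\rz}{{\mathbb R}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qz}{{\mathbb Q}}
\newcommand{\pz}{{\mathbb P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Xr}{X_{\mathrm{reg}}}
\newcommand{\ind}{\mathrm{index}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aut}{\operatorname{Aut}}

\title[The $\hat A$-genus of singular Einstein spaces]
{On the $\hat A$-genus of Einstein spaces with isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
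We show that the Lichnerowicz obstruction fails for Einstein metrics with one
singular point. In every dimension $4k\geq 12$ there is a closed spin manifold
$M$ with $\hat A(M)\neq 0$ which is the metric completion of a smooth metric
with $\Ric=g$ on the complement of a point. The completion is a non-collapsed
limit of closed spin Einstein manifolds. In dimension $8$ we give an example
with $28$ singular points. We also construct positive and Ricci-flat examples
with conical singularities which are bi-Lipschitz to smooth manifolds. They
show that both parts of Schoen's conjecture on $L^\infty$ metrics fail for
Einstein metrics, even if the smooth structure may be changed. In each case we
compute the $L^p\to L^q$ index of the Dirac operator for
$p\geq\frac{n}{n-1}$, $q\leq n$; it differs from $\hat A(M)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed spin manifold of dimension $n=4k$, and $g$ a metric defined
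outside finitely many points. When these points are exact cones, the $L^2$ index
of the Dirac operator is given by Chou's formula \cite{chou}, and the
$L^p\to L^q$ index by that of Legrand and Moroianu \cite{lemo}. For flat
punctures, called fictitious singularities in \cite{lemo}, the index from $L^p$
to its dual equals $\hat A(M)$ as soon as $p\geq\frac{n}{n-1}$. The Dirac operator
of a singular space yields topological obstructions through identities of this
kind, so one would like to know which geometric hypotheses preserve them. We
prove that the Einstein equation does not, even for limits of smooth Einstein
manifolds.

Let $\lambda\in\{0,1\}$. By an \emph{Einstein limit} with constant $\lambda$ we
mean a compact metric space $X$ with two properties. First, $X$ is the completion
of a smooth manifold $(\Xr,g)$ with $\Ric=\lambda g$, and $X\setminus\Xr$ is
finite. Second, $X$ is a Gromov--Hausdorff limit of closed spin $n$-manifolds of
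fixed volume with $\Ric=\lambda g$, the convergence being smooth over $\Xr$.

\begin{theorem}\label{thmmain}
For every $k\geq3$ there exist a closed, simply connected, smooth spin manifold
$M$ of dimension $4k$, a point $O\in M$ and a smooth metric $g$ on
$M\setminus\{O\}$ such that
\[\hat A(M)\neq0,\qquad \Ric(g)=g.\]
The completion of $(M\setminus\{O\},g)$ is $M$, with its given topology, and it
is an Einstein limit.

For $k=2$ there is a closed, simply connected, smooth spin manifold with
$\hat A=1$ homeomorphic to an Einstein limit with constant $1$ and $28$
singular points.
\end{theorem}

The approximating manifolds have $\hat A=0$ by the theorem of Lichnerowicz.
Since $w_2$ and the rational Pontryagin classes are topological invariants, the
same theorem gives:

\begin{cor}
In every dimension $4k\geq8$, some non-collapsed limit of closed manifolds with
$\Ric=g$ is a smoothable topological manifold which carries no smooth metric of
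positive scalar curvature, for any smooth structure.
\end{cor}

This cannot happen in dimension $4$. There the limit is an orbifold with isolated
singularities \cite{bkn}, so it is smooth if it is a topological manifold.

With more singular points we can make the metric conical, and comparable to a
smooth metric.

\begin{theorem}\label{thmcone}
Assume that $(\lambda,k)$ is $(1,4)$ or $(0,2)$, or that $\lambda\in\{0,1\}$ and
$k$ is sufficiently large. There exist an Einstein limit $X$ with constant
$\lambda$ whose singular points are conical, a closed, simply connected, smooth
spin manifold $M^{4k}$ with $\hat A(M)\neq0$, and a bi-Lipschitz homeomorphism
$M\to X$ which is a diffeomorphism outside a smooth circle. For $\lambda=0$, no
smooth manifold homeomorphic to $M$ has a metric of non-negative scalar
curvature.
\end{theorem}

A metric on $M$ is \emph{uniformly Euclidean} if it is bounded above and below
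by smooth metrics. Schoen conjectured \cite[Conj.\ 1.5]{lima} that if $M$ has no
smooth metric of positive scalar curvature, then a uniformly Euclidean metric
which is smooth and of non-negative scalar curvature outside a submanifold of
codimension at least $3$ is Ricci-flat (the obstruction part) and extends
smoothly (the rigidity part). Theorem \ref{thmcone} contradicts the first part
with Einstein metrics. For the second part we obtain:

\begin{cor}\label{corsch}
For every $n\geq8$, some closed $n$-manifold without metrics of positive scalar
curvature carries a uniformly Euclidean metric which is smooth and Ricci-flat
outside a submanifold of codimension $7$, and has unbounded curvature. Thus it
does not extend smoothly in any atlas.
\end{cor}

Finally we show that the Dirac operator detects the approximating manifolds
rather than $M$.

\begin{theorem}\label{thmind}
Let $X$ be one of the spaces constructed for Theorems \ref{thmmain} and
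\ref{thmcone}. For $\frac{n}{n-1}\leq p<\infty$ and $1<q\leq n$, the chiral
Dirac operator from $L^p$ to $L^q$ on $\Xr$ satisfies
\[\ind(D^+_{p,q})=2-2\lambda\neq\hat A(M).\]
\end{theorem}

The closest earlier work is by Cecchini, Frenck and Zeidler \cite{cfz}. They
disproved the obstruction part of Schoen's conjecture, using surgery to build
conical metrics of positive \emph{scalar} curvature on manifolds with
$\hat A\neq0$; for the index of such metrics see also \cite[Example 11]{lott}.
Their closed Einstein examples are round or flat metrics read in a different
atlas. They expected the rigidity part to fail even after a change of atlas,
because of the non-compact Ricci-flat cones over non-round Einstein spheres.
Ge and Qian \cite{geqi} used the $E_8$ surface singularity to obtain
non-smoothable manifolds as \emph{collapsed} limits with positive Ricci curvature.

The local ingredients of our examples are known. The index defect of a homotopy
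sphere bounding a parallelizable manifold goes back to Carr \cite{carr} and
Kreck--Stolz \cite{krst}, and Einstein metrics on such spheres are due to
Boyer--Galicki--Koll\'ar \cite{bgk} and Liu--Sano--Tasin \cite{lst}. Singular
varieties which are topological manifolds appear in \cite{bri, kui}. The
difficulty is global, since surgery does not preserve the Einstein equation.

Here is the plan. The space $X$ is a double cover of $\cz\pz^{2k}$ whose singular
points have homotopy spheres as links. Step 1 provides the metric; for this we
rely on existence and convergence theorems from K\"ahler geometry, which are
stated in Section \ref{secback}. In Step 2 we show that $X$ is smoothable if the
total signature of its Milnor fibers is divisible by $8|bP_{4k}|$, and we compute
$\hat A$ from this signature. Now $|bP_{4k}|$ grows faster than exponentially,
while positivity of the Ricci curvature allows only a branch locus of degree
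about $4k$. Step 3 produces, in this degree, a single singular point with the
required signature. Section \ref{seccone} does the same with many conical points.

\section{Background}\label{secback}

Throughout, $n=2m=4k$ with $k\geq2$, and $\pz^m$ is the complex projective space.

\subsection{Conical points and the index}
A singular point is \emph{conical} with link $L$ if a punctured neighborhood of
it is diffeomorphic to $(0,\epsilon)\times L$ in such a way that
$|\nabla^j(g-g_C)|=O(r^{\delta-j})$ for some $\delta>0$ and all $j\geq0$, where
$g_C=dr^2+r^2g_L$ and $L$ is a closed manifold.

As in \cite{lemo}, $D^+_{p,q}$ denotes the Dirac operator with domain
$C_c^\infty(\Xr,\Sigma^+)\subset L^p$ and target $L^q(\Xr,\Sigma^-)$, and
\[\ind(D^+_{p,q}):=\dim\ker\overline{D^+_{p,q}}-\dim\ker(D^+_{p,q})^*.\]
The last kernel consists of the negative harmonic spinors in $L^{q'}$, where
$\frac1q+\frac1{q'}=1$.

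\subsection{Homotopy spheres}
Let $\Theta_{n-1}$ be the group of oriented homotopy $(n-1)$-spheres. A homotopy
sphere which bounds a parallelizable manifold of signature $\tau$ is standard if
and only if $8b_k$ divides $\tau$, where
\begin{equation}\label{bp}
b_k:=|bP_{4k}|=\frac{3-(-1)^k}{2}\,2^{m-2}(2^{m-1}-1)\cdot
\mathrm{numerator}\left(\frac{|B_m|}{2m}\right)
\end{equation}
and $B_2=\frac16$, $B_4=-\frac1{30},\ldots$ are the Bernoulli numbers
\cite{kemi, lev}. Thus
\[b_2,\ldots,b_6=28,\ 992,\ 8128,\ 261632,\ 1448424448.\]
The denominator $\gamma_m$ of $B_m$ is the product of the primes $p$ with
$p-1\mid m$. It divides $2(2^m-1)$, and it is at most $(m+1)^{2\sqrt m}$.
From \eqref{bp} and $|B_m|=2\zeta(m)m!/(2\pi)^m$ we get
\begin{equation}\label{bpbound}
6b_k\leq 3.01\,(2/\pi)^m\,m!\,\gamma_m\qquad\text{for $m\geq14$.}
\end{equation}
Set $\kappa_k:=2^{m+1}(2^{m-1}-1)$. We shall use that the Pontryagin number
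$\hat A+\sign/\kappa_k$ does not involve the top class $p_k$ \cite[\S1]{hirz}.

\subsection{Brieskorn singularities}
Let $a=(a_1,\ldots,a_m)$ with $a_i\geq2$, and put $a_0:=2$. Denote by $L(a)$ the
link of
\[Y(a):=\{z_0^2+z_1^{a_1}+\cdots+z_m^{a_m}=0\}\subset\cz^{m+1}.\]
It bounds the Milnor fiber, which is parallelizable and simply connected
\cite{mil}. By \cite{bri}, the signature of this fiber is
\begin{equation}\label{sig}
\tau(a)=\sum_{0<j_i<a_i}\sgn\sin\pi\left(\frac{j_0}{a_0}+\cdots+
\frac{j_m}{a_m}\right).
\end{equation}
Join $i\neq j$ in $\{0,\ldots,m\}$ by an edge if $\gcd(a_i,a_j)>1$. Again by
\cite{bri}, $L(a)$ is a homotopy sphere if this graph has two isolated vertices.
The same holds if it has one isolated vertex and another component, with an odd
number of vertices, in which all these greatest common divisors equal $2$.
The classical example is
\begin{equation}\label{class}
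a=(6j\pm1,2,\ldots,2,3),\qquad \tau(a)=(-1)^k\,8j.
\end{equation}
We need a second family.

\begin{lemma}\label{lemsig}
Let $a^*:=(2,3,4,5,\ldots,5)$. Then $L(a^*)$ is a homotopy sphere and
$\tau(a^*)=(-1)^k16s_k$, where $s_2=1$, $s_3=9$ and $s_{k+2}=10s_{k+1}-5s_k$.
In particular $s_4=85$ and $s_k\geq9^{k-2}$.
\end{lemma}
\begin{proof}
The exponent $3$ gives an isolated vertex, and $2,2,4$ give a component of the
required kind. Let
\[f(t):=\sum_{i=1}^2\sum_{j=1}^3\sgn\sin\pi\left(t+1+\frac i3+\frac j4\right).\]
On functions which change sign under translation by $1$, the translation $S$ by
$\frac15$ satisfies $S^5=-1$. Put $T:=S+S^2+S^3+S^4$. Then $S(T+1)=T-1$, so
$(T+1)^5+(T-1)^5=0$, that is, $T^5+10T^3+5T=0$. Since
$\tau(a^*)=(T^{m-3}f)(0)$ by \eqref{sig}, this gives the recursion.

The values $\frac7{12},\frac{10}{12},\frac{11}{12}$ of $\frac i3+\frac j4$
contribute $0,4,4$ to $(Tf)(0)$ and $0,-36,-36$ to $(T^3f)(0)$. By symmetry the
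other three values contribute the same amounts. So $s_2=1$ and $s_3=9$, and
$s_{k+1}\geq9s_k$ follows by induction.
\end{proof}

A hypersurface germ in $\cz^m$ is \emph{of type} $a$ if it has an equation
$\sum z_i^{a_i}+R=0$, where every monomial of $R$ has weight greater than $1$
when $z_i$ is given the weight $1/a_i$. It is \emph{exactly} of type $a$ if one
can take $R=0$. A weighted dilation makes $R$ arbitrarily small. Hence the
double cover branched along the germ has the same oriented link and Milnor fiber
as $Y(a)$. If $\sum_{i=1}^m1/a_i\geq1$, the pair formed by $\cz^m$ and the germ is
log canonical \cite[\S8]{kol}.

\subsection{Limits of K\"ahler--Einstein metrics}
We quote three results.

\begin{theorem}\label{thke}
Let $(X_t)$ be a polarized flat family of normal Gorenstein projective varieties
over a disc, with $X_t$ smooth for $t\neq0$ and $X=X_0$ log terminal. Assume one
of the following:
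\begin{enumerate}
\item $\lambda=1$, and $X$ is a K-polystable Fano variety with discrete
automorphism group;
\item $\lambda=0$, and the relative canonical bundle is trivial.
\end{enumerate}
Then for small $t\neq0$ the $X_t$ carry K\"ahler metrics of fixed volume with
$\Ric=\lambda g$. As $t\to0$ they converge in the Gromov--Hausdorff sense to the
completion of a K\"ahler--Einstein metric on $\Xr$. This completion is naturally
homeomorphic to $X$, and the convergence is smooth over $\Xr$.
\end{theorem}
Case (1) is \cite[Thm.\ 1.1]{ssy}. For case (2) see \cite{rozh} and
\cite[Lemma 2.2]{yzh}. Both rest on \cite{dosu}.

\begin{theorem}[{\cite[Thm.\ 1.4]{lst}}]\label{thlst}
The cone $Y(a)$, with its weighted $\cz^*$-action, is a K-polystable Fano cone if
\[1<\sum_{i=0}^m\frac1{a_i}<1+\frac{m}{\max a_i}.\]
\end{theorem}

\begin{theorem}\label{thas}
In the situation of Theorem \ref{thke}, suppose that the germ of $X$ at $O$ is
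isomorphic to the germ at the vertex of a K-polystable Fano cone $Y(a)$. Then
$O$ is a conical point with link $L(a)$.
\end{theorem}
Indeed, the metric tangent cone at $O$ is $Y(a)$ by \cite{lixu, lwx}, and then
the polynomial convergence is the theorem of Chiu and Sz\'ekelyhidi \cite{chsz},
which extends that of Hein and Sun \cite{hesu}. For $\lambda=0$ see also
\cite[Thm.\ 1.4]{jzh}.

\section{Step 1: Einstein metrics on double covers}

Fix $\lambda\in\{0,1\}$ and set
\[\ell:=m+1-2\lambda,\qquad d:=2\ell.\]

\begin{defi}
Let $a$ be such that $L(a)$ is a homotopy sphere and $\sum_{i=1}^m1/a_i\geq1$. A
hypersurface $Z\subset\pz^m$ of degree $d$ is \emph{$(N,a)$-admissible} if it has
exactly $N$ singular points, all of type $a$.
\end{defi}

Both \eqref{class} and $a^*$ satisfy the conditions on $a$. Let $Z=\{F=0\}$ be
admissible, and let $\pi:X\to\pz^m$ be the double cover $y^2=F$ in the total
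space of $\cO(\ell)$. Write $H:=\pi^*\cO(1)$. Then $X$ is normal and Gorenstein,
and
\begin{equation}\label{can}
K_X=\pi^*\left(K_{\pz^m}+\tfrac12Z\right)=H^{-2\lambda},\qquad
\pi_*\cO_X=\cO\oplus\cO(-\ell).
\end{equation}
For a general form $F'$ of degree $d$ and small $t\neq0$, the cover
$X_t:=\{y^2=F+tF'\}$ is smooth. It also satisfies \eqref{can}, so it is spin.

\begin{prop}\label{propein}
The variety $X$ is an Einstein limit with constant $\lambda$. If the singular
points of $Z$ are exactly of type $a^*$, then those of $X$ are conical.
\end{prop}
\begin{proof}
The pair $(\pz^m,Z)$ is log canonical, so $(\pz^m,\frac12Z)$ and $X$ are log
terminal. For $\lambda=0$ we can apply Theorem \ref{thke} at once.

Let $\lambda=1$. For a divisor $E$ over $\pz^m$ let $A(E)$ be its log
discrepancy, and $S(E)$ the expected vanishing order of $\cO(1)$ along $E$. We
use the valuative criterion of Fujita and Li \cite{fuj}; see \cite{blxu} for
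pairs. K-semistability of $\pz^m$ means that $A(E)\geq(m+1)S(E)$, and log
canonicity means that $\ord_EZ\leq A(E)$. Therefore
\[A(E)-\tfrac12\ord_EZ\geq\tfrac12A(E)\geq\frac{m+1}{4}\cdot2S(E).\]
Since $-(K_{\pz^m}+\frac12Z)=\cO(2)$ and $m+1>4$, the pair $(\pz^m,\frac12Z)$ is
uniformly K-stable. In particular its automorphism group is finite
\cite[Cor.\ 1.3]{blxu}. K-polystability passes to crepant finite Galois covers
\cite[Cor.\ 4.13]{zhu}, so $X$ is K-polystable.

By \eqref{can} we have $H^1(X,\cO_X)=0$, and $\pi$ is the map defined by $|H|$.
So the identity component of $\Aut(X)$ preserves $H$ and maps to
$\Aut(\pz^m,Z)$ with kernel of order at most $2$. It is therefore trivial, and
Theorem \ref{thke} applies.

For $a^*$ we have $\sum_{i=0}^m1/a_i=1+\frac7{12}+\frac{m-3}{5}$. As
$\frac7{12}<\frac35$, the last assertion follows from Theorems \ref{thlst} and
\ref{thas}.
\end{proof}

\section{Step 2: Smooth structures and the $\hat A$-genus}

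Let $Z$ be $(N,a)$-admissible. Near each singular point $O_1,\ldots,O_N$, the
space $X$ is the cone over $L(a)$, smoothly away from the vertex \cite{mil}. So
$X$ is a topological manifold.

\begin{prop}\label{propsm}
Assume that $8b_k$ divides $N\tau(a)$. Then $X$ has a smooth structure $M$ which
agrees with that of $\Xr$ outside a set $\Gamma$ containing the singular points.
If $N=1$ then $\Gamma=\{O_1\}$, and otherwise $\Gamma$ is a smooth circle in $M$.
If $N\geq2$ and the points are conical, then $g$ is uniformly Euclidean on $M$.
\end{prop}
\begin{proof}
The hypothesis says that $N[L(a)]=0$ in $\Theta_{n-1}$. For $N=1$ the link is the
standard sphere, and we identify its cone with a ball. Let $N\geq2$.

For $\varphi\in\mathrm{Diff}^+(S^{n-2})$ define a map of $\rz\times\rz^{n-1}$ by
\[\hat\varphi(s,\rho\omega):=(s,\rho\,\varphi(\omega)),\qquad
\rho\geq0,\ \omega\in S^{n-2}.\]
It is bi-Lipschitz, and it is a diffeomorphism off the $s$-axis. It preserves the
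unit sphere and commutes with dilations and with translations in $s$. Let
$S_\varphi$ be the unit sphere with the smooth structure which is standard away
from the pole $(1,0)$, and has $\hat\varphi$ as a parametrization near that pole.
This is a twisted sphere. By Smale's theorem, $\varphi\mapsto[S_\varphi]$ is a
homomorphism onto $\Theta_{n-1}$. Choose $\varphi$ with $S_\varphi\cong L(a)$, and
put $\varphi_j:=\varphi$ for $j<N$ and $\varphi_N:=\varphi^{1-N}$. Then
\[S_{\varphi_j}\cong L(a)\ \text{ for all $j$},\qquad
\varphi_1\cdots\varphi_N=\mathrm{id}.\]

Taking cones, we get oriented homeomorphisms $\psi_j$ from the unit ball onto
disjoint neighborhoods of the $O_j$. The map $\psi_j$ is a local diffeomorphism
off the half-axis $s\geq0$, and $\psi_j\hat\varphi_j$ is one along the half-axis
$s>0$. In the conical case we use the conical coordinates, so that $\psi_j$ is
bi-Lipschitz for $g$.

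Let $U\subset\rz^{n-1}$ be a small ball about $0$. The manifold $\Xr$ is
connected and oriented, so we can join the blocks
$\psi_j([-\frac12,\frac12]\times U)$ cyclically by disjoint tubes. That is, there
are oriented smooth embeddings $\xi_j:[\frac12,\frac52]\times U\to\Xr$, meeting
the blocks only at their ends, with
\[\xi_j=\psi_j\hat\varphi_j\ \text{ near $s=\tfrac12$},\qquad
\xi_j=\psi_{j+1}(s-3,\cdot)\ \text{ near $s=\tfrac52$},\]
where $\psi_{N+1}:=\psi_1$. Put $\theta_1:=\mathrm{id}$ and
$\theta_{j+1}:=\varphi_j^{-1}\theta_j$, so that $\theta_{N+1}=\mathrm{id}$. The
maps $\psi_j\hat\theta_j$ on the blocks and $\xi_j\hat\theta_{j+1}$ on the tubes
are given by the same formula near each junction. Together they define an open
embedding $(\rz/3N\zz)\times U\to X$ which is a diffeomorphism off the core
circle. We declare it to be smooth, and let $\Gamma$ be the image of the core. In
the conical case this embedding is locally bi-Lipschitz for $g$, which proves the
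last claim.
\end{proof}

\begin{prop}\label{propahat}
The manifold $M$ is simply connected and spin, and
\begin{equation}\label{ahat}
\hat A(M)=2-2\lambda+\frac{N\tau(a)}{\kappa_k}.
\end{equation}
\end{prop}
\begin{proof}
Let $V:=X_t$ for a small $t\neq0$. It is obtained from $X$ by replacing the $N$
cones with Milnor fibers. By Novikov additivity,
\begin{equation}\label{nov}
\sign(V)=\sign(M)+N\tau(a).
\end{equation}
The ramification divisor of $V$ is ample, and is isomorphic to a smooth
hypersurface of $\pz^m$. So $V$ is simply connected by the Lefschetz theorem. The
links and Milnor fibers are simply connected, hence so are $\Xr$ and $M$ by van
Kampen's theorem.

Put $h:=c_1(H)$. Both $V$ and $\Xr$ are regular zero sets of sections of the
pull-back of $\cO(d)$ to the total space of $\cO(\ell)$. So on both of them
$c_1=2\lambda h$, and the total Pontryagin class is
\[(1+h^2)^{m+1}(1+\ell^2h^2)(1+d^2h^2)^{-1}.\]
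Restriction from $M$ to $M\setminus\Gamma\subset\Xr$ is injective on cohomology
in degrees at most $n-2$. Thus $w_2(M)=0$, and $p_1,\ldots,p_{k-1}$ are given by
the same multiples of powers of $h$ on $M$ and on $V$. Moreover $h^m$ evaluates
to $2$ on both. Therefore $\hat A+\sign/\kappa_k$ takes the same value on $M$ and
on $V$. Finally, by Riemann--Roch and \eqref{can},
\[\hat A(V)=\chi(V,H^{-\lambda})=\chi(\pz^m,\cO(-\lambda))+
\chi(\pz^m,\cO(-\lambda-\ell))=2-2\lambda.\]
Together with \eqref{nov} this gives \eqref{ahat}.
\end{proof}

\section{Step 3: A single singular point}

In this section $\lambda=1$, so $\ell=m-1$. We look for a point of type
\eqref{class} with $j$ a multiple of $b_k$. It is well known that nested
expressions such as $(x_2-x_1^\ell)^2+(x_3-x_2^\ell)^2+\cdots$ create very large
exponents in low degree. Here we must prescribe the exponent modulo $6b_k$, and
also avoid any other singular point, including at infinity.

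Put $a_2=\cdots=a_{m-1}=2$ and $a_m=3$. Consider non-constant monomials
$\mu_i(x_1,\ldots,x_{i-1})$ for $2\leq i\leq m$, and $\mu(x_1,\ldots,x_m)$. Give
$x_1$ the weight $w_1:=1$, and recursively give $x_i$ the weight $w_i$ of
$\mu_i$. Let $W$ be the weight of $\mu$. We call these monomials a \emph{chain of
weight $W$} if
\begin{enumerate}
\item[(C1)] $\deg\mu\leq d$, and $a_i\deg\mu_i\leq d$ for $2\leq i\leq m$;
\item[(C2)] $a_iw_i<W$ for $2\leq i\leq m$;
\item[(C3)] for each $1\leq i\leq m$, either $dw_i>W$, or else $i\leq m-2$ and
$\mu_{i+1}=x_i^\ell$.
\end{enumerate}

\begin{prop}\label{propchain}
If there is a chain of weight $W$, then there is a hypersurface of degree $d$ in
$\pz^m$ with only one singular point, of type $(W,2,\ldots,2,3)$.
\end{prop}
\begin{proof}
Let $I:=\{i;\ dw_i>W\}$. By (C1), the polynomials
\[F=c\,\mu+\sum_{i=2}^mc_i(x_i-\mu_i)^{a_i}+\sum_{i\in I}c_i'x_i^d,\]
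homogenized with a variable $x_0$, form a linear system of degree $d$. At a base
point we have $x_i=0$ for $i\in I$. For $i\notin I$ the system contains
$(x_0^{\ell-1}x_{i+1}-x_i^\ell)^2$ by (C3), so $x_{i+1}=0$ implies $x_i=0$. By
descending induction, the only base point is the origin of $\cz^m$. By Bertini's
theorem, a general member is smooth elsewhere.

At the origin use the coordinates $z_1:=x_1$ and $z_i:=x_i-\mu_i$, with weights
$1/W$ and $1/a_i$. By (C2) and induction on $i$,
\[x_i=z_1^{w_i}+\text{terms of weight greater than }w_i/W.\]
Hence $\mu-z_1^W$, and $x_i^d$ for $i\in I$, contain only terms of weight greater
than $1$. Up to such terms, $F=cz_1^W+\sum c_iz_i^{a_i}$.
\end{proof}

For $m\geq14$ define $r\geq3$ by $2^r<\ell<2^{r+1}$, and put $s:=\ell-r$.

\begin{lemma}\label{lemchain}
Let $m\geq14$. Every odd $W$ with $\ell^s\leq W<2\ell^s$ is the weight of a chain.
\end{lemma}
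\begin{proof}
We use $s$ variables for the powers of $\ell$, and $r$ further variables to
assemble all the digits of $W$ simultaneously by repeated squaring. Set
$\mu_{i+1}:=x_i^\ell$ for $1\leq i<s$, so that $w_i=\ell^{i-1}$ for $i\leq s$.
Write $W=\sum_{i=1}^s\delta_i\ell^{i-1}$ with $0\leq\delta_i<\ell$ for $i<s$ and
$\ell\leq\delta_s<2\ell$. For $0\leq j\leq r$ let
\[W_j:=\sum_{i=1}^s\lfloor\delta_i/2^j\rfloor\,\ell^{i-1}.\]
For $j<r$, the number $W_j-2W_{j+1}$ is the weight of a square-free monomial
$\nu_j$ in $x_1,\ldots,x_s$. Note that $s+1=m-r$, and define
\begin{align*}
\mu_{m-r}&:=\prod_{i=1}^sx_i^{\lfloor\delta_i/2^r\rfloor},&
\mu_{m-j}&:=x_{m-j-1}^2\,\nu_j\quad(1\leq j<r),\\
\mu_m&:=x_s,&\mu&:=x_{m-1}^2\,\nu_0.
\end{align*}
Then $w_{m-j}=W_j$ for $1\leq j\leq r$, and $\mu$ has weight $W_0=W$.

In $\mu_{m-r}$ the exponent of $x_s$ is $1$, $2$ or $3$, and the others are at
most $1$. So all the displayed monomials have degree at most $s+2\leq\ell$, and
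$\mu_m$ has degree $1$. This gives (C1). Since $W$ is odd we have $2W_j<W$ for
$j\geq1$, and also $3\ell^{s-1}<W$. This gives (C2). Finally, for $i\geq s$ we have
$dw_i\geq d\ell^{s-1}=2\ell^s>W$, which gives (C3).
\end{proof}

\begin{lemma}\label{lemnum}
For even $m\geq14$ we have $6b_k\leq\ell^s$.
\end{lemma}
\begin{proof}
By \eqref{bpbound} it suffices to show that
\[\gamma_m\leq Q_m:=\frac{\ell^{\ell-r}}{3.01\,(2/\pi)^m\,m!}.\]
For $m\leq36$ this is read from the following table.
\[\begin{array}{c|ccccccc}
m&14&16&18&20&22&24&26,\ldots,36\\ \hline
\gamma_m&6&510&798&330&138&2730&\leq1919190\\
Q_m>&200&2000&1500&10^4&10^5&10^6&10^7
\end{array}\]
For $m\geq38$ we use $\gamma_m\leq2^{m+1}$, $m!\leq e\sqrt m\,(m/e)^m$,
$\ell^\ell\geq m^{m-1}/e$ and $\ell^r\leq m^{\log_2m}$. Since
$\log(6.02\,e^2)<3.8$ and $\log(\pi e/4)>0.758$, the claim reduces to
\[3.8+\left(\tfrac32+\log_2m\right)\log m\leq0.758\,m.\]
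At $m=38$ the left side is below $28.4$ and the right side is above $28.8$. For
$m\geq38$ the derivative of the left side is less than $\frac13$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Let $k\geq3$. We claim that there is a chain of weight $W=6j\pm1$, with $j$ a
positive multiple of $b_k$. For $m\geq14$, Lemma \ref{lemnum} shows that
$[\ell^s,2\ell^s)$ contains an integer congruent to $1$ modulo $6b_k$, and Lemma
\ref{lemchain} applies. In the four remaining cases we give $\mu$ and the last
few $\mu_i$; the others are $\mu_i=x_{i-1}^\ell$.
\begin{itemize}
\item For $m=6$, $W=5951=6b_3-1$:
\[\mu_6=x_5^3,\qquad \mu=x_6^3x_4^2x_3^3x_1.\]
\item For $m=8$, $W=48769=6b_4+1$:
\[\mu_7=\mu_8=x_5^2,\qquad \mu=x_6^2x_5^6x_4^2x_3x_2^2.\]
\item For $m=10$, $W=1569793=6b_5+1$:
\[\mu_8=x_6^8,\qquad \mu_9=\mu_{10}=x_8,\qquad
\mu=x_8x_7^2x_5^5x_4^2x_3^3x_2x_1^4.\]
\item For $m=12$, $W=8690546689=6b_6+1$:
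\[\mu_{11}=x_9^4x_8x_7^2x_6x_5x_2^2,\qquad \mu_{12}=x_{10},\qquad
\mu=x_{11}^5x_{10}x_9^9x_6x_3^3.\]
\end{itemize}
The weights $w_i$ which are not powers of $\ell$ are $1875$, $4802$, $472392$ and
$880641531$ respectively, and (C1)--(C3) hold in each case.

Proposition \ref{propchain} now gives a $(1,a)$-admissible hypersurface with $a$
as in \eqref{class}, and $\tau(a)$ is a non-zero multiple of $8b_k$. The theorem
follows from Propositions \ref{propein}, \ref{propsm} and \ref{propahat}.

Let $k=2$, so $d=6$. Let $G(x_1,x_2)$ be an equation of the union of four lines
and a conic in general position. This sextic has $14$ nodes and six distinct
points at infinity. Take
\[F=G(x_1,x_2)+c\,(x_3^2-1)^3+c'\,x_4^5(x_4-1).\]
The leading form of $F$ has an isolated critical point, so $Z$ is smooth at
infinity. For general $c,c'$, a sum of critical values of the three summands
vanishes only if each of them does. So $Z$ has exactly $14\cdot2\cdot1=28$
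singular points. They are of type $(5,2,2,3)$, with $\tau=8$. Since
$28\cdot8=8b_2=\kappa_2$, the same three propositions give a manifold with
$\hat A=1$.
\end{proof}

\section{Conical singularities}\label{seccone}

The exponents used in Step 3 violate the inequality of Theorem \ref{thlst}. We
therefore turn to points of type $a^*$, and we must prescribe their number
exactly. As in Chmutov's construction of nodal hypersurfaces, we separate the
variables.

\begin{prop}\label{propcount}
Let $a=a^*$. Let $P_1,\ldots,P_m$ be Laurent polynomials in $t$ with non-negative
integer coefficients. Assume that the coefficients of $P_i$ are at most $d/a_i$,
and that $(a_i-1)P_i(1)\leq d-1$. Let $N$ be the constant term of $P_1\cdots P_m$.
Then there is an $(N,a)$-admissible hypersurface whose singular points are
exactly of type $a$.
\end{prop}
\begin{proof}
We use a theorem of Thom \cite{thom}, see also \cite[Prop.\ 5.2]{eks}: partitions
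of $d$ assigned to finitely many points of $\cz$ are the ramification data of a
polynomial of degree $d$ as soon as their total ramification is $d-1$.

Write $P_i=\sum_cn_i(c)t^c$. There is thus a polynomial $f_i$ of degree $d$ with
exactly $n_i(c)$ critical points over each integer $c$, all of local degree $a_i$,
whose remaining $d-1-(a_i-1)P_i(1)$ critical points are simple and have prescribed
distinct non-integer values. We choose these remaining values, for all $i$, so
that together with $1$ they are linearly independent over $\qz$.

The hypersurface defined by $F:=\sum f_i(x_i)$ is smooth at infinity. Its singular
points are the $m$-tuples of critical points whose critical values add up to zero.
All these values must then be integers. So there are $N$ singular points, and near
each of them $F=\sum z_i^{a_i}$ in suitable coordinates.
\end{proof}

\begin{lemma}\label{lemdig}
Let $\beta:=\lfloor(d-1)/8\rfloor\geq2$. Every integer $N$ with
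$1\leq N\leq\beta^m$ occurs in Proposition \ref{propcount}.
\end{lemma}
\begin{proof}
Write $N-1=\sum_{j=1}^m\epsilon_j\beta^{j-1}$ with $0\leq\epsilon_j<\beta$. Put
$u_i:=(m+1)^{i-1}$ and
\[P_i:=1+\beta\,t^{u_i}+\epsilon_i\,t^{-(u_1+\cdots+u_{i-1})}.\]
The coefficients are at most $\beta$ and $P_i(1)\leq2\beta$, so the hypotheses of
Proposition \ref{propcount} hold. Expand the product, choosing the second summand
for $i\in I$ and the third for $i\in J$, where $I\cap J=\emptyset$. The exponent
of $t$ is
\[\sum_{i=1}^m\left(\mathbf 1_I(i)-\#\{j\in J;\ j>i\}\right)u_i.\]
Each bracket has absolute value at most $m$, so the sum vanishes only if every
bracket does. If $J$ has at least two elements, the bracket at $i=\min J$ is
negative. So either $I=J=\emptyset$, or $J=\{j\}$ and $I=\{1,\ldots,j-1\}$. The
constant term is therefore $1+\sum\epsilon_j\beta^{j-1}=N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcone}]
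In each case we realize a number $N$ for which $8b_k$ divides $16Ns_k$. By Lemma
\ref{lemsig} and Propositions \ref{propein}--\ref{propahat}, this yields $X$ and
$M$, with
\[\hat A(M)=2-2\lambda+(-1)^k\,\frac{16Ns_k}{\kappa_k}.\]

For $(\lambda,k)=(0,2)$ we have $d=10$. Take
\[P_1=4+5t^{-1},\quad P_2=3+t,\quad P_3=2+t,\quad P_4=2.\]
Then $N=98$ and $16N=7\cdot8b_2$. So $\hat A(M)=9$.

For $(\lambda,k)=(1,4)$ we have $d=14$. Take
\[P_1=7t^{-1}+2t^{-2}+t^{-3},\quad P_2=4+2t,\quad P_3=3+t,\quad P_4=2+t,\]
and $P_5=\cdots=P_8=2$. Since $P_2P_3P_4=24+32t+14t^2+2t^3$, we get
$N=254\cdot16=4064$. Then $16N=8b_4=\kappa_4$, so $\hat A(M)=85$.

For large $k$, we deduce from \eqref{bpbound}, the bound
$\gamma_m\leq(m+1)^{2\sqrt m}$ and Stirling's formula that
\[\limsup_{k\to\infty}\frac{b_k^{1/m}}{m}\leq\frac2{\pi e}<\frac14=
\lim_{k\to\infty}\frac\beta m.\]
So Lemma \ref{lemdig} allows $N=b_k$, for both values of $\lambda$. Since
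$8b_k\geq\kappa_k$, we get $|\hat A(M)|\geq2\cdot9^{k-2}-2$.

For $\lambda=0$ we thus have $|\hat A(M)|>2^{m-1}=\operatorname{rank}\Sigma^\pm$,
both for $k=2$ and for large $k$. On a closed manifold of non-negative scalar
curvature harmonic spinors are parallel, so there $|\hat A|\leq2^{m-1}$. This
proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corsch}]
Take the product of the Ricci-flat example $M^8$ with a flat torus $T^{n-8}$. As
$\hat A(M)\neq0$, the product has no metric of positive scalar curvature
\cite{grla}. The links of the singular points of $M$ are exotic $7$-spheres,
because $\tau(a^*)=16$ is not divisible by $224$. So the tangent cones are not
flat, and the curvature is unbounded.
\end{proof}

\section{The $L^p\to L^q$ index}

The formula of \cite{lemo} requires exact cones, so we determine the harmonic
spinors directly. Let $X$ be as in Proposition \ref{propein}, and let $U_\rho$ be
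the $\rho$-neighborhood of its singular set. Bishop's inequality on the $X_t$
shows that $U_\rho$ has volume at most $C\rho^n$. Taking limits of the
Cheeger--Colding cut-off functions \cite[Thm.\ 6.33]{chco} on the $X_t$, we obtain
for small $\rho$ Lipschitz functions $\chi_\rho:X\to[0,1]$ which vanish on
$U_\rho$, equal $1$ outside $U_{2\rho}$, and satisfy
\begin{equation}\label{cut}
\rho|d\chi_\rho|+\rho^2|\Delta\chi_\rho|\leq C.
\end{equation}
Here $\Delta=\operatorname{div}\operatorname{grad}$, in the sense of
distributions.

\begin{lemma}\label{lempar}
Every harmonic spinor $\phi\in L^{\frac n{n-1}}(\Xr,\Sigma)$ is parallel. If
$\lambda=1$ then $\phi=0$.
\end{lemma}
\begin{proof}
The Lichnerowicz formula reads
\begin{equation}\label{lich}
\tfrac12\Delta|\phi|^2=|\nabla\phi|^2+\tfrac{n\lambda}{4}|\phi|^2.
\end{equation}
By the refined Kato inequality $|\nabla\phi|^2\geq\frac n{n-1}|d|\phi||^2$ for
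harmonic spinors \cite{cgh}, the function $u:=|\phi|^{\frac{n-2}{n-1}}$ is
subharmonic where it is positive. So for $c>0$, the function $v:=\max(u-c,0)$ is
locally Lipschitz on $\Xr$, it belongs to $L^{\frac n{n-2}}$, and $\Delta v$ is a
non-negative measure. By \eqref{cut} and H\"older's inequality,
\[\int\chi_\rho\,\Delta v=\int v\,\Delta\chi_\rho\leq
C\,\|v\|_{L^{\frac n{n-2}}(U_{2\rho})}\to0\qquad\text{as $\rho\to0$.}\]
Thus $v$ is harmonic. If $u$ were not constant, we could choose $c$ such that $v$
vanishes on an open set but not identically. This is impossible on the connected
manifold $\Xr$. Hence $|\phi|$ is constant, and \eqref{lich} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmind}]
The volume is finite and $p,q'\geq\frac n{n-1}$. By Lemma \ref{lempar}, both
kernels in the definition of the index consist of parallel spinors, and both
vanish if $\lambda=1$.

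Let $\lambda=0$. Negative parallel spinors are bounded, so they lie in the kernel
of the adjoint. Let $\phi$ be a positive parallel spinor. Fix a small $\rho$ and
put $\eta_j:=\frac1j\sum_{i=j+1}^{2j}\chi_{4^{-i}\rho}$. The differentials of the
summands have disjoint supports and bounded $L^n$ norms, so
$\|d\eta_j\|_{L^n}\leq Cj^{\frac1n-1}$. Since $q\leq n$, we get $\eta_j\phi\to\phi$
in $L^p$ and $D^+(\eta_j\phi)\to0$ in $L^q$. After smoothing the $\eta_j$, this
shows that $\phi\in\ker\overline{D^+_{p,q}}$.

It remains to count the parallel spinors. The manifold $\Xr$ is simply connected,
K\"ahler and Ricci-flat, so $\Sigma^+$ and $\Sigma^-$ are the bundles of
$(0,j)$-forms with $j$ even, respectively odd. There is a line of parallel forms
for $j=0$ and one for $j=m$, and both are positive. Let $0<j<m$. The conjugate of
a parallel $(0,j)$-form is holomorphic, so it extends to a resolution $\tilde X$
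of the log terminal variety $X$ \cite[Thm.\ 1.4]{gkkp}. But log terminal
singularities are rational, so by Hodge symmetry and \eqref{can},
\[\dim H^0(\tilde X,\Omega^j)=\dim H^j(X,\cO_X)=0.\]
So the index is $2$.

In both cases the index differs from $\hat A(M)$ by \eqref{ahat}, since
$N\tau(a)\neq0$.
\end{proof}

\section{Possible extensions}

We have not obtained one example with all the features of Theorems \ref{thmmain}
and \ref{thmcone}. The metric of Theorem \ref{thmmain} is not claimed to be
conical or uniformly Euclidean. In Theorem \ref{thmcone} the metric singularities
are isolated, but the smooth structure is modified along a circle through them.
It would be interesting to find a manifold with $\hat A\neq0$ and a positive
Einstein metric with a single conical point. We also leave open whether one
singular point suffices in dimension $8$, and whether Theorem \ref{thmcone} holds
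for all $k\geq2$.

\end{document}
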